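# Post-Newtonian Dynamics at Order 2.5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a self-gravitating collisionless gas in an asymptotically flat spacetime, governed by the Einstein–Vlasov equations with a large velocity of light $c$. Rigorous post-Newtonian approximations for isolated systems have so far stopped at order $c^{-2}$. We reach the order $c^{-5}$ of gravitational radiation reaction. For initial fields of minimal energy, the matter follows the 2.5 post-Newtonian equations of motion with an error $O(c^{-6})$ over any finite Newtonian time span. No symmetry or smallness of the matter distribution is assumed. As an application we obtain exact solutions of Einstein's equations in which two stars orbit each other and the orbit shrinks at Peters' rate, for any prescribed number of revolutions.

## 1 Introduction

The orbital period of the Hulse–Taylor pulsar decreases at the rate which Peters [15] computed from general relativity. Such computations rest on an expansion in $1/c$, in which the order $c^{-2n}$ beyond Newton's theory is called $n$PN. The corrections at 1PN and 2PN are conservative. The reaction of the matter to its own gravitational radiation enters at 2.5PN [5, 7]. These derivations are formal, and it has long been objected that they do not show any solution of Einstein's equations to behave in this way [9].

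Kunze and Spohn [12] stated the mathematical problem: prove that the true motion stays close to that of the effective equations, up to the order of radiation damping. They studied an electromagnetic substitute, rigid charges coupled to the Maxwell field. Even there, their error bound for the trajectories is as large as the effect of the damping. We treat Einstein's equations themselves, with a collisionless gas as matter.

Set Newton's constant equal to one and let $\varepsilon=1/c$. With $\tau$ the time and $t=\tau/\varepsilon$, the metric is
$$ds^2=-N^2dt^2+g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad x\in\mathbb R^3 .$$
The matter has the phase space mass density $f(\tau,x,v)$, where $v$ is the covariant momentum per unit mass. It obeys the Vlasov equation
$$\partial_\tau f+\{f,\mathcal H\}=0,\qquad \mathcal H=\varepsilon^{-2}(\mathfrak h-1),\qquad \mathfrak h=N\sqrt{1+\varepsilon^2g^{ij}v_iv_j}-\varepsilon\beta\cdot v, \tag{1.1}$$
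with $\{a,b\}=\nabla_xa\cdot\nabla_vb-\nabla_va\cdot\nabla_xb$. Let $\Pi$ be the momentum conjugate to $g$. We use the Hamiltonian of [1, 17],
$$\mathcal K=\frac1{16\pi}\int\Big[\frac N{\sqrt g}\Big(|\Pi|_g^2-\tfrac12(\mathrm{tr}_g\Pi)^2\Big)+\Pi^{ij}(\mathrm{Lie}_\beta g)_{ij}-N\Gamma+W^k\partial_kN\Big]dx+\varepsilon^2\!\int f\,\mathfrak h\,dx\,dv. \tag{1.2}$$
Here $\Gamma=\sqrt g\,g^{ij}(\Gamma^k_{il}\Gamma^l_{jk}-\Gamma^k_{ij}\Gamma^l_{kl})$ and $W^k=\sqrt g\,(g^{ij}\Gamma^k_{ij}-g^{ik}\Gamma^j_{ij})$, so that $\Gamma+\partial_kW^k$ is the scalar curvature density. Einstein's equations are
$$\frac{\delta\mathcal K}{\delta N}=0,\qquad \frac{\delta\mathcal K}{\delta\beta}=0,\qquad \partial_tg=16\pi\frac{\delta\mathcal K}{\delta\Pi},\qquad \partial_t\Pi=-16\pi\frac{\delta\mathcal K}{\delta g}. \tag{1.3}$$
The first two are the constraints. When they hold, $\mathcal K$ is the ADM mass.

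To describe the effective dynamics, put
$$\rho=\int f\,dv,\qquad U=\mathcal U[f]=|x|^{-1}*\rho,\qquad U_{ij}=(x_ix_j|x|^{-3})*\rho .$$
At order zero one has the Vlasov–Poisson system, with Hamiltonian $\mathcal H_0(f)=\frac12|v|^2-U$. Let $\mathrm{tf}$ denote the trace-free part. Along this system the quadrupole moment $Q=\mathrm{tf}\int\rho\,x\otimes x$ has the second and third time derivatives
$$Q^{(2)}_{ij}(f)=\mathrm{tf}\int f\,(2v_iv_j-U_{ij}),\qquad Q^{(3)}_{ij}(f)=2\,\mathrm{tf}\int f\,(v_i\partial_jU+v_j\partial_iU-v\cdot\nabla U_{ij}). \tag{1.4}$$
We take (1.4) as a definition for arbitrary $f$. The 2.5PN equation of motion is
$$\partial_\tau\bar f+\{\bar f,\bar{\mathcal H}(\bar f)\}=0,\qquad \bar{\mathcal H}=\mathcal H_0+\varepsilon^2\mathcal H_1+\varepsilon^4\mathcal H_2+\varepsilon^5\mathcal H_{\rm rr}, \tag{1.5}$$
$$\mathcal H_{\rm rr}(f)=\tfrac25\,Q^{(3)}_{ij}(f)\,(v_iv_j-U_{ij}). \tag{1.6}$$
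The conservative terms $\mathcal H_1,\mathcal H_2$ are defined in Section 3. The term (1.6) is Schäfer's form [19] of the radiation reaction, formally equivalent to the Burke–Thorne force [4]. Equation (1.5) is of first order in time and has no runaway solutions on the time span considered.

We prove that $f-\bar f=O(\varepsilon^6)$. The error is thus of the order of the next term in the expansion, and smaller than the damping. We then apply this to a binary star.

For asymptotically flat spacetimes the Newtonian limit is due to Rendall [18], who also used a collisionless gas. Oliynyk [13] established 1PN for fluids and named 2.5PN as the order which a suitable gauge should reach. To our knowledge 1PN has remained the best rigorous result on the equations of motion. Expansions of any order are known in the spatially periodic case [14]. The far field of solutions close to Minkowski space is treated in [21], and model equations with damping in [2, 11]. A formal kinetic theory at 2.5PN is given in [10].

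The gauge and the formal expansion come from [1, 19]. The new step is to use the *gradient of the ADM mass* with respect to the wave degrees of freedom as the field variable. It vanishes for the field of least energy, and it satisfies a symmetric hyperbolic equation with a source of order $\varepsilon^5$. All nonlinear terms can then be handled by energy estimates. Only one linear wave has to be expanded, and only near the matter, so no divergent integrals occur.

## 2 Scales

Lengths, masses and the time $\tau$ are measured on the scale of the Newtonian motion. Fix any $0\le f^0\in C_0^\infty(\mathbb R^6)$ and any $T>0$. The Vlasov–Poisson system has a global smooth solution $f^{\rm N}$ with datum $f^0$, and its support is bounded for $\tau\le T$ [16]. The field moves on the faster scale $t$ and must be controlled for $0\le t\le T/\varepsilon$. A dot always denotes $\partial_t$.

Fix also an integer $k\ge5$ and put $s=k+6$. The initial matter distribution may be $f^0$, or more generally any $f^0_\varepsilon\ge0$ supported in a fixed compact set with
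$$\|f^0_\varepsilon-f^0\|_{H^s}\le C\varepsilon^2 . \tag{2.1}$$
Let $\mathcal B\subset\mathbb R^6$ be a ball such that the Newtonian characteristics starting in this compact set stay inside it, at distance at least $2$ from $\partial\mathcal B$, for $\tau\le T$. Distribution functions will be supported in $\overline{\mathcal B}$, and Hamiltonians are regarded as functions on $\mathcal B$. Constants may depend on these choices, but not on $\varepsilon$.

We use the coordinate conditions of [1],
$$g=(1+\phi)\delta+h,\qquad \Pi=LV+\kappa,\qquad N=1+\nu . \tag{2.2}$$
Here $(LV)_{ij}=\partial_iV_j+\partial_jV_i-\frac23\delta_{ij}\,\mathrm{div}V$. The tensors $h,\kappa$ are transverse and trace-free (TT) for the Euclidean metric. Every symmetric tensor in $L^2$ is the orthogonal sum of a scalar function times $\delta$, a tensor $LV$, and its TT part. We will find $\phi,\nu\sim\varepsilon^2$, $\beta,V\sim\varepsilon^3$ and $h\sim\varepsilon^4$. The damping is caused by a part of $h$ of size $\varepsilon^5$.

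Write $\Phi=(z,\Pi)$ with $z=(g-\delta,\nu,\beta)$, and put $\mathsf d\Phi=(\nabla z,\Pi)$. Let $\mathcal X_r$ be the space of fields (2.2) with $z\in L^6$ and $\mathsf d\Phi\in H^r(\mathbb R^3)$. This is our notion of asymptotic flatness. We use the norms
$$\|\Phi\|_0^2=\frac1{16\pi}\int\Big(\tfrac12|\nabla h|^2+2|\kappa|^2+|\nabla\phi|^2+|\nabla\nu|^2+|LV|^2+|L\beta|^2\Big),\qquad \|\Phi\|_r^2=\sum_{|\alpha|\le r}\|\partial^\alpha\Phi\|_0^2 ,$$
which are equivalent to $\|\mathsf d\Phi\|_{H^r}$. The scalar product of $\mathcal X_0$ is $\langle\cdot,\cdot\rangle$, and $\nabla\mathcal K$ is the gradient with respect to it.

Let $P\Phi=(h,\kappa)$ be the orthogonal projection onto the wave variables, and put
$$\mathcal A(h,\kappa)=(2\kappa,\tfrac12\Delta h).$$
This operator generates the free wave group, which is unitary on each $P\mathcal X_r$.

The Hamiltonian (1.2) has the structure
$$\mathcal K=\int a(z)(\mathsf d\Phi,\mathsf d\Phi)\,dx+\varepsilon^2\int f\,\mathfrak h\,dx\,dv, \tag{2.3}$$
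where the quadratic form $a(z)$ is analytic near $z=0$. Inserting (2.2), the quadratic part of the first term is
$$\tfrac12\langle B_0\Phi,\Phi\rangle=\frac1{16\pi}\int\Big(\tfrac14|\nabla h|^2+|\kappa|^2-\tfrac12|\nabla\phi|^2-2\nabla\phi\cdot\nabla\nu+|LV|^2+LV:L\beta\Big). \tag{2.4}$$
Thus $B_0$ is the identity on $P\mathcal X_r$. It acts on $(\phi,\nu)$ and on $(V,\beta)$ by constant invertible $2\times2$ matrices.

It remains to choose the initial field. Following the choice made in [12] for the Maxwell field, we take the field of least energy for the given matter distribution.

## 3 Main results

We first parametrize the field by $\nabla\mathcal K$.

**Lemma 3.1.** *Let $5\le r\le s$, and let $f$ range over a bounded subset of $H^{r-1}$. For small $|\varepsilon|$ and small $w=(w_h,w_\kappa)\in P\mathcal X_r$, the equation*
$$\nabla\mathcal K(\Phi)=w \tag{3.1}$$
*has a unique small solution $\Phi(\varepsilon,f,w)\in\mathcal X_r$. It is a convergent power series in $(\varepsilon,\varepsilon^2f,w)$. So is the corresponding $\mathfrak h$, with values in $H^{r+1}(\mathcal B)$.*

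**Proof.** By (2.3), for $\Psi=(z',\Pi')$ we have
$$D\mathcal K\,\Psi=\int(F_1\cdot\mathsf d\Psi+F_0\cdot z'),\qquad F_1=2a(z)\,\mathsf d\Phi,\quad F_0=a'(z)(\mathsf d\Phi,\mathsf d\Phi)+\varepsilon^2\!\int f\,\partial_z\mathfrak h\,dv. \tag{3.2}$$
By the Sobolev product rules, $F_1\in H^r$ and $F_0\in L^{6/5}\cap H^{r-1}$ depend analytically on $(\varepsilon,\varepsilon^2f,\Phi)$. The field $\mathsf d(\nabla\mathcal K)$ is obtained from $F_1$ and $F_0$ by Fourier multipliers of degree $0$ and $-1$. Since $L^{6/5}\subset\dot H^{-1}$, the map $\nabla\mathcal K$ is analytic into $\mathcal X_r$. Its $\Phi$-derivative at the origin is the invertible operator $B_0$, so the analytic implicit function theorem applies. Finally $z\in H^{r+1}_{\rm loc}$, which gives the claim for $\mathfrak h$. $\square$

We call $\Phi_*(\varepsilon,f)=\Phi(\varepsilon,f,0)$ the *static field*. A related truncation of Einstein's equations was proposed in [20].

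The substitution $(\varepsilon,\beta,\Pi)\to-(\varepsilon,\beta,\Pi)$ preserves $\mathcal K$. Hence in $\Phi_*$ the fields $g,N$ are even in $\varepsilon$, while $\beta,\Pi$ are odd. From (2.4), the leading terms are
$$\phi=2\varepsilon^2U,\quad \nu=-\varepsilon^2U,\quad \beta=-2V=\varepsilon^3\beta_3,\qquad \mathrm{div}\,L\beta_3=16\pi\int vf\,dv . \tag{3.3}$$
Define the mechanical energy $E_\varepsilon$ by $\mathcal K(\Phi_*)=\varepsilon^2\int f+\varepsilon^4E_\varepsilon(f)$, and let $\mathcal H_*$ be the Hamiltonian (1.1) in the field $\Phi_*$. Since $\Phi_*$ is a critical point of $\mathcal K$,
$$\mathcal H_*=\frac{\delta E_\varepsilon}{\delta f}=\mathcal H_0+\varepsilon^2\mathcal H_1+\varepsilon^4\mathcal H_2+O(\varepsilon^6). \tag{3.4}$$
This defines $\mathcal H_1$ and $\mathcal H_2$. They are polynomials in $f$, computed from finitely many Poisson equations by the usual ADM iteration [19]. We do not need their explicit form.

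The reduced system consists of the Vlasov equation (1.1) and
$$\partial_t\,P\Phi=\mathcal Aw,\qquad \Phi=\Phi(\varepsilon,f,w). \tag{3.5}$$
Besides (1.5) we will use the conservative equation
$$\partial_\tau f^{\rm c}+\{f^{\rm c},\mathcal H_*(f^{\rm c})\}=0. \tag{3.6}$$

**Lemma 3.2.** *For small $\varepsilon>0$, the system (1.1), (3.5) with $f(0)=f^0_\varepsilon$ and $w(0)=0$ has a classical solution for $0\le\tau\le T$, with $f$ supported in $\mathcal B$. It satisfies Einstein's equations (1.3), and*
$$\|f-f^{\rm N}\|_{H^s}\le C\varepsilon^2,\qquad \|w\|_s\le C\varepsilon^4,\qquad \|\dot w\|_r\le C(\|\mathcal Aw\|_r+\varepsilon^5)\quad(r=s-1,\,s-2). \tag{3.7}$$
*Equations (1.5) and (3.6) also have solutions $\bar f$ and $f^{\rm c}$ with datum $f^0_\varepsilon$. They are supported in $\mathcal B$ and obey the first bound in (3.7).*

The proof is given in Appendix A. Let $f_5$ be the smooth solution of the linear equation
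$$\partial_\tau f_5+\{f_5,\mathcal H_0(f^{\rm N})\}+\{f^{\rm N},\mathcal H_{\rm rr}(f^{\rm N})-\mathcal U[f_5]\}=0,\qquad f_5(0)=0. \tag{3.8}$$
Our main result is the following.

**Theorem 3.3.** *For small $\varepsilon$, the Einstein–Vlasov system with initial data $f^0_\varepsilon$ and $\Phi_*(\varepsilon,f^0_\varepsilon)$ has a classical asymptotically flat solution for $0\le\tau\le T$. Uniformly on this interval the following hold.*

*(a) The matter follows the 2.5PN dynamics (1.5):*
$$\|f(\tau)-\bar f(\tau)\|_{H^k}\le C\varepsilon^6 .$$
*Each particle trajectory $(x(\tau),v(\tau))$ stays within $C\varepsilon^6$ of the characteristic of (1.5) with the same initial point.*

*(b) One has $\|f-f^{\rm c}-\varepsilon^5f_5\|_{H^k}\le C\varepsilon^6$.*

*(c) With $Q^{(n)}=Q^{(n)}(f^{\rm N})$ and $J(f)=\int f\,x\wedge v$, the matter loses energy and angular momentum according to*
$$E_\varepsilon(f)\Big|_0^\tau=-\frac{\varepsilon^5}5\int_0^\tau Q^{(3)}_{ij}Q^{(3)}_{ij}\,d\tau'+O(\varepsilon^6),\qquad J_i(f)\Big|_0^\tau=-\frac{2\varepsilon^5}5\int_0^\tau\epsilon_{ijl}\,Q^{(2)}_{jm}Q^{(3)}_{lm}\,d\tau'+O(\varepsilon^6).$$

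For the binary star, put $\mathbf n=(\cos\vartheta,\sin\vartheta,0)$ and $\mathbf l=(-\sin\vartheta,\cos\vartheta,0)$.

**Theorem 3.4.** *Fix masses $m_1,m_2>0$ with sum $M$, and an angle $\vartheta_0>0$. There are constants $R,C,d_0$ with the following property. For each $d\ge d_0$ and $\varepsilon\le\varepsilon_0(d)$ there is a solution as in Theorem 3.3 whose matter consists of two disjoint stars. They have rest masses $m_1,m_2$ and lie within distance $R$ of their centres of mass $X_1(\tau),X_2(\tau)$. There is a frequency $\Omega_\varepsilon$ with $|\Omega_\varepsilon^2d^3-M|\le C/d$ such that, for $\vartheta=\Omega_\varepsilon\tau\in[0,\vartheta_0]$,*
$$\Big|\frac{X_1-X_2}{d}-\Big[1-p\big(\vartheta-\tfrac34\sin\vartheta\big)\Big]\mathbf n-p\Big[\tfrac34\vartheta^2-\tfrac32(1-\cos\vartheta)\Big]\mathbf l\,\Big|\le\frac{Cp}d, \tag{3.9}$$
*where*
$$p=\frac{64}5\,\frac{m_1m_2M}{c^5d^4\,\Omega_\varepsilon}.$$

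The secular terms in (3.9) say that the separation decreases at the mean rate $\frac{64}5m_1m_2M/(c^5d^3)$, and the period at the relative rate $\frac{96}5m_1m_2M/(c^5d^4)$. These are Peters' values.

**Remarks 3.5.** (a) Given $f$ and $P\Phi$, the equations $(1-P)\nabla\mathcal K=0$ contain the constraints and determine the other components of $\Phi$. The resulting ADM mass, as a function of $P\Phi$, has gradient $w$ and a Hessian close to the identity. So $\Phi_*$ is its strict local minimum.

(b) The proof is unchanged for any $w(0)$ with $\|w(0)\|_s\le C\varepsilon^6$. By geometric uniqueness [8], the spacetime obtained is part of the maximal Cauchy development of its data.

(c) The time $T$ is arbitrary but fixed as $c\to\infty$. We do not reach the times of order $c^5$ on which the orbit changes by a finite fraction. Our stars are weakly self-gravitating, their orbit is circular, and their positions refer to the coordinates (2.2).

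## 4 Expansion of the gravitational force

### 4.1 The field as a function of $f$ and $w$

Put
$$S(f)=\int f\,v\otimes v\,dv+\frac1{4\pi}\nabla U\otimes\nabla U .$$
With $r=x-x'$, Fourier transformation gives
$$\mathrm{tf}\int\partial_{y_i}|y-x'|^{-1}\,\partial_{y_j}|y-x|^{-1}dy=-2\pi\,\mathrm{tf}\,\frac{r_ir_j}{|r|^3},\qquad\text{hence}\qquad 2\,\mathrm{tf}\int S\,dx=Q^{(2)}(f). \tag{4.1}$$

**Lemma 4.1.** *In the setting of Lemma 3.1,*
$$P\Phi=w+\varepsilon^4u_4+\varepsilon^5u_5+\mathcal R,\qquad u_4=\big(16\pi(-\Delta)^{-1}S^{\rm TT},0\big),\quad u_5=\big(0,-(UL\beta_3)^{\rm TT}\big), \tag{4.2}$$
*where $D_f\mathcal R=O(\varepsilon^6+\varepsilon^2\|w\|_r)$ and $D_w\mathcal R=O(\varepsilon^2+\|w\|_r)$. Moreover, in $H^{r+1}(\mathcal B)$,*
$$\mathcal H=\mathcal H_*+\mathcal L_0w+\varepsilon\mathcal L_1w+O\big(\varepsilon^2\|w\|_r+\varepsilon^{-2}\|w\|_r^2\big), \tag{4.3}$$
*with*
$$\mathcal L_0w=-\tfrac12w_h^{ij}(x)v_iv_j-\frac1{4\pi}\int w_h^{ij}(y)\,\partial_iU(y)\,\partial_{y_j}|x-y|^{-1}dy, \tag{4.4}$$
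$$\mathcal L_1w=\frac1{8\pi}|x|^{-1}*(w_\kappa:L\beta_3)+v_i\,K_{ijl}*(Uw_\kappa^{jl}). \tag{4.5}$$
*Here $K$ is homogeneous of degree $-2$ and smooth away from the origin.*

**Proof.** For $f=0$ we have $\Phi=w+O(\|w\|_r^2)$, independently of $\varepsilon$. Every factor $f$ in the power series carries $\varepsilon^2$. So for (4.2) it suffices to compute $P\Phi_*$ up to $O(\varepsilon^6)$. By (2.4) and parity, $h$ starts at order $\varepsilon^4$ and $\kappa$ at order $\varepsilon^5$.

Consider a metric $g=e^{2\sigma}\delta$, with covariant derivative $\mathsf D$. The variation of $\int(W^k\partial_kN-N\Gamma)$ in a TT direction $h'$ is
$$\int e^{-\sigma}(NR_{ij}-\mathsf D_i\mathsf D_jN)\,h'_{ij}.$$
Up to multiples of $\delta_{ij}$ we have $R_{ij}=-\partial_i\partial_j\sigma+\partial_i\sigma\,\partial_j\sigma$ and $\mathsf D_i\mathsf D_jN=\partial_i\partial_jN-\partial_i\sigma\,\partial_jN-\partial_j\sigma\,\partial_iN$. Hence, again up to such multiples,
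$$e^{-\sigma}(NR_{ij}-\mathsf D_i\mathsf D_jN)=-\partial_j\big[e^{-\sigma}(N\partial_i\sigma+\partial_iN)\big]+2e^{-\sigma}\partial_i\sigma\,\partial_jN .$$
The first term on the right is orthogonal to $h'$. By (3.3), the second is $-2\varepsilon^4\partial_iU\partial_jU$ to leading order. The matter term contributes $-8\pi\varepsilon^4\int f\,h'_{ij}v_iv_j$ to $16\pi D\mathcal K\,h'$. At order $\varepsilon^4$ the equation $D\mathcal K\,h'=0$ therefore reads
$$\tfrac12\int\nabla h:\nabla h'=8\pi\varepsilon^4\int S:h',$$
which gives $u_4$.

Next, up to a multiple of $\delta$ and an error $O(\varepsilon^7)$,
$$16\pi\,\delta\mathcal K/\delta\Pi=2N(1+\phi)^{1/2}\,\Pi+(1+\phi)L\beta .$$
Since $N(1+\phi)^{1/2}=1+O(\varepsilon^4)$, the vanishing of the TT part at order $\varepsilon^5$ gives $u_5$.

For (4.3), consider $\mathcal K^\circ(f,w)=\mathcal K(\Phi)-\langle w,\Phi\rangle$ with $\Phi=\Phi(\varepsilon,f,w)$. By (3.1),
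$$D_w\mathcal K^\circ=-P\Phi,\qquad D_f\mathcal K^\circ\varphi=\int\varphi\,(\varepsilon^2+\varepsilon^4\mathcal H).$$
Equating the mixed derivatives at $w=0$ and using (4.2), we obtain
$$\int\varphi\,\big(D_w\mathcal H|_{w=0}\big)w=-\big\langle w,\,D_f(u_4+\varepsilon u_5)\varphi\big\rangle+O(\varepsilon^2).$$
The function $\varepsilon^2\mathcal H$ is analytic with values in $H^{r+1}(\mathcal B)$. The last identity determines the Taylor coefficients of its $w$-linear part up to order $\varepsilon^3$, and (4.3) follows. Formulas (4.4) and (4.5) result from
$$\langle w,u_4\rangle=\frac12\int w_h:S,\qquad \langle w,u_5\rangle=-\frac1{8\pi}\int w_\kappa:UL\beta_3 .\qquad\square$$

We note two consequences. First, $U\in L^4$ and $L\beta_3\in L^{12/7}$, so $UL\beta_3\in L^{6/5}\subset\dot H^{-1}$. Hence
$$u_5=\mathcal A\tilde u(f),\quad\text{where }\tilde u:H^{r-1}\to P\mathcal X_r\text{ is a bounded quadratic map.} \tag{4.6}$$
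Second, let $f$ be bounded in $H^s$. Then the integrands in (4.5) are $w_\kappa$ times a locally integrable function which is $O(|y|^{-3})$ at infinity. We put derivatives on the second factor of each convolution and use $\|\partial^\alpha w_\kappa\|_{L^6\cap L^\infty}\le C\|\nabla w_\kappa\|_{H^{|\alpha|+1}}$. This gives
$$\|\mathcal L_1w\|_{C^{k+1}(\mathcal B)}\le C\|\mathcal Aw\|_{k+2}. \tag{4.7}$$

### 4.2 Expansion of the wave

From now on $(f,w)$ is the solution of Lemma 3.2. By (3.7), $\|\partial_\tau f\|_{H^{s-1}}\le C$ and $\|\dot w\|_{s-1}\le C\varepsilon^4$. Differentiating the power series (4.3) shows that $\partial_\tau\mathcal H$ is bounded in $H^s(\mathcal B)$. Hence
$$\|\partial_\tau^2f\|_{H^{s-2}}\le C. \tag{4.8}$$
By (3.5) and (4.2), $w=w_4+w_5+w_{\mathcal R}$, where
$$w_n=-\varepsilon^n\int_0^te^{(t-t')\mathcal A}\dot u_n(t')\,dt',\qquad w_{\mathcal R}=-\int_0^te^{(t-t')\mathcal A}\dot{\mathcal R}(t')\,dt'.$$

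**Lemma 4.2.** *One has $\|\mathcal Aw\|_{s-2}\le C\varepsilon^5$ and $\|w-w_4\|_{s-2}\le C\varepsilon^6$.*

**Proof.** We use the identity
$$\mathcal A\int_0^te^{(t-t')\mathcal A}Y\,dt'=-Y(t)+e^{t\mathcal A}Y(0)+\int_0^te^{(t-t')\mathcal A}\dot Y\,dt'.$$
For $Y=\dot u_4$ and $Y=\dot{\tilde u}$ we have $\|Y\|_{s-1}\le C\varepsilon$ and, by (4.8), $\|\dot Y\|_{s-1}\le C\varepsilon^2$. Since $t\le T/\varepsilon$, it follows with (4.6) that
$$\|\mathcal Aw_4\|_{s-1}\le C\varepsilon^5,\qquad \|w_5\|_{s-1}\le C\varepsilon^6 .$$
By Lemma 4.1,
$$\|\dot{\mathcal R}\|_r\le C(\varepsilon^7+\varepsilon^2\|\dot w\|_r),\qquad r=s-1,\ s-2. \tag{4.9}$$
With $r=s-1$ this gives $\|w_{\mathcal R}\|_{s-1}\le C\varepsilon^5$, and hence $\|\mathcal Aw\|_{s-2}\le C\varepsilon^5$. Now (3.7) yields $\|\dot w\|_{s-2}\le C\varepsilon^5$. Using (4.9) again, with $r=s-2$, we get $\|w_{\mathcal R}\|_{s-2}\le C\varepsilon^6$. $\square$

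It remains to expand the linear wave $w_4$. Write $\langle y\rangle=(1+|y|^2)^{1/2}$ and
$$\mathfrak r(t)=\varepsilon^6+\varepsilon^5\langle t\rangle^{-3/2},\qquad\text{so that}\qquad\int_0^T\mathfrak r(\tau/\varepsilon)\,d\tau\le C\varepsilon^6. \tag{4.10}$$

**Lemma 4.3.** *The $h$-component of $w_4$ equals $-\frac45\varepsilon^5Q^{(3)}(f(\tau))+e(t,y)$, where*
$$|\partial_y^\alpha e(t,y)|\le C\,\mathfrak r(t)\langle y\rangle^{3/2},\qquad |\alpha|\le k+1 .$$

**Proof.** Let $\mathsf P(\omega)$, $\omega\in S^2$, be the symbol of the TT projection. It is even in $\omega$. Let $Y^\sharp(\omega,q)$ be the integral of a tensor field $Y$ over the plane $\omega\cdot y=q$. Polar coordinates in Fourier space give
$$\cos(\sigma\sqrt{-\Delta})\,(-\Delta)^{-1}Y^{\rm TT}(y)=\frac1{8\pi^2}\int_{S^2}\mathsf P(\omega)\,Y^\sharp(\omega,\omega\cdot y+\sigma)\,d\omega .$$
With $Y(\tau)=\partial_\tau S$ we conclude that
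$$(w_4)_h(t,y)=-\frac{2\varepsilon^5}\pi\int_{S^2}\mathsf P(\omega)\int_0^tY^\sharp(\tau-\varepsilon\sigma;\,\omega,\omega\cdot y+\sigma)\,d\sigma\,d\omega. \tag{4.11}$$

The total mass is conserved, so $\nabla\partial_\tau U$ and $\nabla\partial_\tau^2U$ are $O(|y|^{-3})$. By (4.8), $Y$ and $\partial_\tau Y$ are therefore $O(\langle y\rangle^{-5})$, together with their spatial derivatives up to order $k+1$. Their plane integrals are $O(\langle q\rangle^{-3})$.

Replacing $\tau-\varepsilon\sigma$ by $\tau$ changes the inner integral in (4.11) by at most
$$C\varepsilon\int_0^\infty\sigma\,\langle\omega\cdot y+\sigma\rangle^{-3}d\sigma\le C\varepsilon\langle y\rangle .$$
Extending that integral to $\sigma=\infty$ changes it by $O(\langle t\rangle^{-2})$ if $t\ge2|y|$, and by $O(1)$ otherwise. In both cases the change is at most $C\langle y\rangle^{3/2}\langle t\rangle^{-3/2}$.

In the remaining expression we symmetrize under $\omega\to-\omega$. Since $Y^\sharp(-\omega,-q)=Y^\sharp(\omega,q)$, the inner integral becomes $\frac12\int Y\,dy$. The mean of $\mathsf P$ over $S^2$ is $\frac25\mathrm{tf}$. Indeed, it commutes with rotations, and $\mathsf P(\omega)$ is a projection of rank two in the five-dimensional space of trace-free symmetric tensors. By (4.1) we arrive at
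$$-\tfrac85\varepsilon^5\,\mathrm{tf}\int Y\,dy=-\tfrac45\varepsilon^5\,\partial_\tau Q^{(2)}(f)=-\tfrac45\varepsilon^5Q^{(3)}(f)+O(\varepsilon^7).$$
The last step uses $\mathcal H=\mathcal H_0(f)+O(\varepsilon^2)$. For $\alpha\ne0$ the same argument applies to $\partial^\alpha Y$, whose integral vanishes. $\square$

### 4.3 Summary of the expansion

**Lemma 4.4.** *Along the true solution, $\|\nabla_{x,v}(\mathcal H-\bar{\mathcal H}(f))\|_{H^k(\mathcal B)}\le C\,\mathfrak r(t)$.*

**Proof.** By (4.3), (3.7), (4.7) and Lemma 4.2,
$$\mathcal H=\mathcal H_*+\mathcal L_0w_4+O(\varepsilon^6)\quad\text{in }H^{k+1}(\mathcal B).$$
Formula (4.4) makes sense for every bounded tensor $w_h$. By (4.1), a constant trace-free tensor $c_{ij}$ is mapped to $-\frac12c_{ij}(v_iv_j-U_{ij})$. For $c_{ij}=-\frac45\varepsilon^5Q^{(3)}_{ij}$ this is exactly $\varepsilon^5\mathcal H_{\rm rr}$.

It remains to bound $\nabla_{x,v}\mathcal L_0e$ in $C^k(\mathcal B)$. The first term of (4.4) is controlled directly by Lemma 4.3. In the integral, we split off a large ball by a smooth cutoff. Inside the ball we put the derivatives on $e\,\partial U$. Outside we put them on the kernel. At least one $x$-derivative is taken, so the integrand there is $O(\mathfrak r\,|y|^{3/2-2-3})$, which is integrable. The lemma now follows from (3.4). $\square$

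## 5 Comparison of the full and the effective system

We prove Theorem 3.3. Existence is contained in Lemma 3.2. We use the standard commutator estimate
$$\big|\big(\{\varphi,a\},\varphi\big)_{H^r}\big|\le C\|\nabla a\|_{H^r}\|\varphi\|_{H^r}^2,\qquad r\ge5. \tag{5.1}$$

The map $\bar{\mathcal H}:H^k\to H^{k+1}(\mathcal B)$ is Lipschitz on bounded sets, uniformly in $\varepsilon$. Suppose that $\tilde f$ is supported in $\mathcal B$, is bounded in $H^{k+1}$, and has datum $f^0_\varepsilon$. Suppose also that it solves (1.5) with a residual $\mathcal E$ on the right-hand side. Subtracting the two equations and using (5.1) and Gronwall's lemma gives
$$\sup_{\tau\le T}\|\tilde f-\bar f\|_{H^k}\le C\int_0^T\|\mathcal E\|_{H^k}\,d\tau. \tag{5.2}$$

For $\tilde f=f$ the residual is $-\{f,\mathcal H-\bar{\mathcal H}(f)\}$. Thus Lemma 4.4 and (4.10) prove the first part of (a). The two characteristic vector fields are uniformly Lipschitz and differ by $O(\mathfrak r)$, which proves the second part.

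For (b), take $\tilde f=f^{\rm c}+\varepsilon^5f_5$. Since $f^{\rm c}=f^{\rm N}+O(\varepsilon^2)$, we have
$$\bar{\mathcal H}(\tilde f)=\mathcal H_*(f^{\rm c})+\varepsilon^5\big(\mathcal H_{\rm rr}(f^{\rm N})-\mathcal U[f_5]\big)+O(\varepsilon^6).$$
By (3.6) and (3.8) the residual is $O(\varepsilon^6)$, and (5.2) applies.

For (c), Lemma 4.4 and (3.4) give
$$\partial_\tau E_\varepsilon(f)=\int f\{\mathcal H_*,\mathcal H\}=-\varepsilon^5\int f\{\mathcal H_{\rm rr},\mathcal H_0\}+O(\mathfrak r).$$
We have $\mathcal H_{\rm rr}=\frac15Q^{(3)}_{ij}\,\delta Q^{(2)}_{ij}/\delta f$ and $\int f\{\delta Q^{(2)}/\delta f,\mathcal H_0\}=Q^{(3)}$. So the integral on the right equals $\frac15Q^{(3)}_{ij}Q^{(3)}_{ij}$.

The functional $E_\varepsilon$ is rotation invariant, so $\int f\{x\wedge v,\mathcal H_*\}=0$. Since $Q^{(2)}$ transforms as a tensor,
$$\int f\{(x\wedge v)_i,\mathcal H_{\rm rr}\}=\tfrac25\epsilon_{ijl}\,Q^{(3)}_{jm}Q^{(2)}_{lm}.$$
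We integrate in $\tau$ and replace $f$ by $f^{\rm N}$ in the terms of order $\varepsilon^5$. This completes the proof. $\square$

## 6 The orbit of a binary star

We prove Theorem 3.4. First we construct a binary which rotates rigidly under the conservative dynamics. By Theorem 3.3(b), it then suffices to follow $f_5$.

### 6.1 Construction of the binary

For $\eta\ge0$, let $F(u)=u\,e^{-\eta/u}$ for $u>0$ and $F(u)=0$ otherwise. Put $G(u)=\int F(u-\frac12|v|^2)\,dv$. We also write $\mathcal U[\sigma]=|x|^{-1}*\sigma$ for a spatial density $\sigma$.

**Lemma 6.1.** *For small $\eta>0$ and $a=1,2$ there is a smooth radial solution of $\psi_a=\mathcal U[G(\psi_a)]-\lambda_a$, with $\lambda_a>0$, whose density $G(\psi_a)$ has compact support and mass $m_a$. There is $c_0>0$ such that*
$$\int\sigma\,\mathcal U[\sigma]\le(1-c_0)\int\frac{\sigma^2}{G'(\psi_a)}+C\Big|\int\sigma\Big|^2+C\Big|\int y\,\sigma\Big|^2 \tag{6.1}$$
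*for all $\sigma$ which vanish where $G'(\psi_a)$ does. This inequality persists under uniformly small changes of $\psi_a$.*

The proof is given in Appendix B. We fix such an $\eta$, so that $F$ is smooth. Choose $R$ so large that $\psi_a(y)-\frac12|v|^2<0$ near the boundary of $\mathcal D=\{|y|\le R,\ |v|\le R\}$. Rigidly rotating Newtonian solutions were constructed in [6]. We need smooth ones, and their continuation to $\varepsilon>0$.

**Lemma 6.2.** *For large $d$ and $0\le\varepsilon\le\varepsilon_0(d)$ there is $f^0_\varepsilon$ whose rigid rotation about the third axis, with a frequency $\Omega_\varepsilon$, solves (3.6). It consists of two stars of masses $m_a$, with centres $x_a$ on the first axis and $x_1-x_2=(d,0,0)$. Condition (2.1) holds with $f^0=f^0_0$. Moreover $\Omega_\varepsilon=\Omega_0+O(\varepsilon^2)$ and $\Omega_0^2d^3=M+O(d^{-1})$.*

**Proof.** Introduce parameters $(\omega,\theta)$ near $(M,m_2/M)$, and set
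$$x_1=(\theta d,0,0),\qquad x_2=((\theta-1)d,0,0),\qquad \Omega^2=\omega d^{-3}.$$
On star $a$ write $x=x_a+y$ and $f=F(\mathcal E_a(y,v))$. We solve
$$\mathcal E_a=\Omega\,(x\wedge v)_3-\mathcal H_*(f)-\lambda_a-\mu_ay_1,\qquad \int F(\mathcal E_a)=m_a,\qquad \int y_1F(\mathcal E_a)=0 \tag{6.2}$$
for $\mathcal E_a\in H^s(\mathcal D)$ and real numbers $\lambda_a,\mu_a$. We require $\mathcal E_a$ to be invariant under the two reflections
$$(y_3,v_3)\to-(y_3,v_3)\qquad\text{and}\qquad(y_2,v_1,v_3)\to-(y_2,v_1,v_3).$$
This class is preserved, because $\mathcal H_*$ is covariant under Euclidean motions and under $v\to-v$.

First let $\varepsilon=0$. Then (6.2) depends smoothly on $(d^{-1/2},\omega,\theta)$, up to $d=\infty$. There it is solved by $\mathcal E_a=\psi_a-\frac12|v|^2$ and $\mu_a=0$.

The linearization at this solution is Fredholm of index zero, since $\mathcal U$ is compact. An element of its kernel satisfies $\gamma=\mathcal U[F'\gamma]-\lambda-\mu y_1$. Thus $\gamma$ does not depend on $v$, and $\sigma=G'(\psi_a)\gamma$ has $\int\sigma=0$ and $\int y\sigma=0$. Multiplying by $\sigma$ and using (6.1) gives $\sigma=0$. Then $\gamma=-\lambda-\mu y_1$ vanishes on the star, and the kernel is trivial.

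So (6.2) is solvable for large $d$. Completing the square in $v$, the density of star $a$ is $\rho_a=G(\tilde\psi_a)$, where
$$\tilde\psi_a=U+\tfrac12\Omega^2|x_\perp|^2-\lambda_a-\mu_ay_1$$
and $x_\perp$ is the projection of $x$ to the orbital plane. As $d\to\infty$, $\tilde\psi_a\to\psi_a$ uniformly.

We have $\int\rho_a\,\partial_1\tilde\psi_a=0$, and a star exerts no net force on itself. Therefore
$$d^2\mu_1=\omega\theta-m_2+O(d^{-1}),\qquad d^2\mu_2=\omega(\theta-1)+m_1+O(d^{-1}),$$
with errors that are small in $C^1$ with respect to $(\omega,\theta)$. The leading Jacobian has determinant $\omega\neq0$. Hence $\mu_1=\mu_2=0$ has a nondegenerate solution $(\omega,\theta)=(M,m_2/M)+O(d^{-1})$. The mutual forces cancel, so $m_1x_1+m_2x_2=0$. By elliptic regularity this solution $f^0$ is smooth.

Now fix $d$. The system (6.2), together with $\mu_1=\mu_2=0$, has an invertible linearization in the unknowns $(\mathcal E_a,\lambda_a,\mu_a,\omega,\theta)$. It is smooth in all variables, because by translation invariance $\theta$ enters only through $x\wedge v$. It is also even in $\varepsilon$. The implicit function theorem gives a solution which differs from the Newtonian one by $O(\varepsilon^2)$. Finally (6.2) implies $\{f,\mathcal H_*-\Omega(x\wedge v)_3\}=0$, which is the condition for rigid rotation. $\square$

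### 6.2 Response to the radiation reaction

In this subsection $\Omega=\Omega_0$ and $\vartheta=\Omega\tau\le2\vartheta_0$. Constants are independent of $d$.

By the reflection symmetries, the inertia tensor of $f^{\rm N}$ is diagonal in the rotating frame. The difference of its first two entries is $q=m_1m_2d^2/M+O(1)$. Hence
$$Q^{(3)}=-4q\Omega^3(\mathbf n\otimes\mathbf l+\mathbf l\otimes\mathbf n)=O(d^{-5/2}). \tag{6.3}$$
In particular $\mathcal H_{\rm rr}(f^{\rm N})$ is independent of time in the rotating frame, and is $O(d^{-5/2})$ on the stars.

Let $m_a\xi_a$ and $m_a\zeta_a$ be the integrals of $xf_5$ and $vf_5$ over star $a$. Put $\xi=\xi_1-\xi_2$ and $\zeta=\zeta_1-\zeta_2$. By (3.8), $f_5$ has integral zero over each star. The total momentum of $f^{\rm N}$ vanishes and all mutual forces cancel, so (3.8) also gives $m_1\xi_1+m_2\xi_2=0$.

We first bound the internal deformation of the stars. In the rotating frame $f^{\rm N}=F(\mathcal E)$, with $\mathcal E=\mathcal E_a$ on star $a$. Integrating (3.8) along the flow of $\mathcal E$ shows that $f_5=F'(\mathcal E)\gamma$, where
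$$\partial_\tau\gamma=\big\{\gamma+\mathcal H_{\rm rr}-\mathcal U[f_5],\,\mathcal E\big\},\qquad\gamma(0)=0 .$$
Multiply by $F'(\mathcal E)(\gamma+\mathcal H_{\rm rr}-\mathcal U[f_5])$ and integrate. The right-hand side gives zero. With $\|\gamma\|^2=\int F'(\mathcal E)\gamma^2$ we obtain an identity of Antonov's type [3],
$$\|\gamma\|^2-\int f_5\,\mathcal U[f_5]=-2\int f_5\,\mathcal H_{\rm rr}.$$
Let $\sigma_a$ be the spatial density of $f_5$ on star $a$. By the Cauchy–Schwarz inequality,
$$\sum_a\int\frac{\sigma_a^2}{G'(\tilde\psi_a)}\le\|\gamma\|^2,\qquad\|\sigma_a\|_{L^1}\le C\|\gamma\|.$$
The interaction of $\sigma_1$ with $\sigma_2$ is $O(d^{-1}\|\gamma\|^2)$. For large $d$, inequality (6.1) therefore yields
$$\|\gamma\|\le C\big(|\xi|+d^{-5/2}\big). \tag{6.4}$$

Next we take the moments of (3.8) over each star. The self-forces cancel because their kernels are odd. In the mutual forces we expand the kernels about the separation $r=d\,\mathbf n$, using $\int\sigma_a=0$ and $\int y\rho_a=0$. This gives
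$$\partial_\tau\xi=\zeta+\tfrac45Q^{(3)}\partial_\tau r,$$
$$\partial_\tau\zeta=-\frac M{d^3}\big(\xi-3\mathbf n\,(\mathbf n\cdot\xi)\big)+\frac{2M}5\nabla_r\frac{Q^{(3)}_{ij}r_ir_j}{|r|^3}+O\big(d^{-4}\|\gamma\|+d^{-11/2}\big).$$

Put $b=\frac{32}5q\Omega^5d$, which is of order $d^{-9/2}$. By (6.3), the two terms containing $Q^{(3)}$ are $-\frac b{2\Omega}\mathbf n$ and $-\frac b2\mathbf l\,(1+O(d^{-1}))$. Rescale by $\xi=b\Omega^{-2}\hat\xi$ and $\zeta=b\Omega^{-1}\hat\zeta$. Using (6.4), we find
$$\frac{d\hat\xi}{d\vartheta}=\hat\zeta-\tfrac12\mathbf n,\qquad \frac{d\hat\zeta}{d\vartheta}=-\hat\xi+3\mathbf n\,(\mathbf n\cdot\hat\xi)-\tfrac12\mathbf l+O\big(d^{-1}(1+|\hat\xi|)\big),$$
with zero initial data. Without the error term the solution is
$$\hat\xi=-\big(2\vartheta-\tfrac32\sin\vartheta\big)\mathbf n+\big(\tfrac32\vartheta^2-3+3\cos\vartheta\big)\mathbf l .$$
By Gronwall's lemma, the error term changes it by $O(d^{-1})$.

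Finally apply Theorem 3.3(b) for fixed $d$, with $T=2\vartheta_0/\Omega$. The true stars stay close to the Newtonian ones and keep their masses. Their centres satisfy
$$X_1-X_2=d\,\mathbf n(\Omega_\varepsilon\tau)+\varepsilon^5\xi(\tau)+O_d(\varepsilon^6).$$
Since $2\varepsilon^5b\,\Omega^{-2}=p\,d\,(1+O(d^{-1}))$, this gives (3.9) once $\varepsilon_0(d)$ is small enough. $\square$

## Appendix A: Proof of Lemma 3.2

### A.1 Bounding the Hessian

Let $B$ be the $\Phi$-derivative of $\nabla\mathcal K$. It is symmetric on $\mathcal X_0$. Assume that $\|\Phi\|_s\le C\varepsilon^2$ and $\|f\|_{H^s}\le C$. By analyticity, $B-B_0=O(\varepsilon^2)$ on $\mathcal X_r$ for $5\le r\le s$.

Let $\Psi_1,\Psi_2$ be fields with $z$-components $z_1,z_2$. By (2.3),
$$\langle(B-B_0)\Psi_1,\Psi_2\rangle=\int\big[b_0\,\mathsf d\Psi_1\,\mathsf d\Psi_2+b_1(z_1\,\mathsf d\Psi_2+z_2\,\mathsf d\Psi_1)+b_2\,z_1z_2\big],$$
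where
$$b_0=2(a(z)-a(0)),\qquad b_1=2a'(z)\,\mathsf d\Phi,\qquad b_2=a''(z)(\mathsf d\Phi,\mathsf d\Phi)+\varepsilon^2\!\int f\,\partial_z^2\mathfrak h\,dv .$$
These coefficients satisfy
$$\|b_0\|_{L^\infty}+\|\nabla b_0\|_{H^s}+\|b_1\|_{H^s}+\|b_2\|_{W^{s,3/2}}\le C\varepsilon^2 .$$
As $z_i\in L^6$, the norm of the form on $\mathcal X_0$ is bounded by $C(\|b_0\|_{L^\infty}+\|b_1\|_{L^3}+\|b_2\|_{L^{3/2}})$. The same bound applies to its time derivative. Hence, as operators on $\mathcal X_0$,
$$\|B-B_0\|\le C\varepsilon^2,\qquad \|\dot B\|\le C\big(\|\dot\Phi\|_{s-1}+\varepsilon^2\|\dot f\|_{H^{s-1}}\big). \tag{A.1}$$

We claim that also
$$\|[\partial^\alpha,B]\Psi_1\|_0\le C\varepsilon^2\|\Psi_1\|_{s-1},\qquad|\alpha|\le s. \tag{A.2}$$
By Leibniz' rule the commutator is a sum of forms of the same type, with $\partial^{\alpha'}b_i$ and $\partial^{\alpha''}\Psi_1$, where $\alpha'+\alpha''=\alpha$ and $\alpha'\ne0$. We bound the factor of $\mathsf d\Psi_2$ in $L^2$ and the factor of $z_2$ in $L^{6/5}$.

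- The products $\partial^{\alpha'}b_0\,\partial^{\alpha''}\mathsf d\Psi_1$ and $\partial^{\alpha'}b_1\,\partial^{\alpha''}\mathsf d\Psi_1$ lie in $L^2$, because $H^{s-1}$ is an algebra. The second is also in $L^1$, hence in $L^{6/5}$.
- The product $\partial^{\alpha'}b_1\,\partial^{\alpha''}z_1$ lies in $L^2$ for the same reason if $\alpha''\neq0$. If $\alpha''=0$, we use $z_1\in L^\infty$.
- The product $\partial^{\alpha'}b_2\,\partial^{\alpha''}z_1$ lies in $L^{3/2}\cdot L^6\subset L^{6/5}$.

Each norm is at most $C\varepsilon^2\|\Psi_1\|_{s-1}$, which proves (A.2).

### A.2 Approximate solutions

Take $\chi\in C_0^\infty(\mathcal B)$ equal to $1$ at distance at least $1$ from $\partial\mathcal B$. Let $\Theta$ be the orthogonal projection onto frequencies at most $\Lambda$, in $\mathbb R^3$ or in $\mathbb R^6$. We evaluate $\Phi,\mathcal H,B$ at $(\varepsilon,\chi f,w)$. For $f=\Theta f$ and $w=\Theta Pw$ we solve
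$$\partial_\tau f=-\Theta\{f,\chi\mathcal H\},\qquad \partial_t\,\Theta P\Phi=\mathcal Aw,\qquad f(0)=\Theta f^0_\varepsilon,\quad w(0)=0. \tag{A.3}$$
By (3.1), $D_w\Phi=B^{-1}$. So the second equation reads
$$\mathcal M\dot w=\mathcal Aw-\mathcal F,\qquad \mathcal M=\Theta PB^{-1}P\Theta,\qquad \mathcal F=\Theta P\,D_f\Phi\,(\chi\dot f). \tag{A.4}$$
On the range of $\Theta P$, the operator $\mathcal M$ is symmetric and close to the identity. Hence (A.3) is an ordinary differential equation in a Hilbert space.

Assume on some time interval that
$$\|f-\Theta f^{\rm N}\|_{H^s}\le1,\qquad \|w\|_s\le\varepsilon^3 . \tag{A.5}$$
Then $\|\Phi\|_s\le C\varepsilon^2$. Lemma 4.1, which does not involve the dynamics, gives $\mathcal H=\mathcal H_0(\chi f)+O(\varepsilon^2)$ in $H^{s+1}(\mathcal B)$. Consequently $\|\dot f\|_{H^{s-1}}\le C\varepsilon$. By (4.2) with $r=s$, and by (A.4),
$$\|\mathcal F\|_s\le C\varepsilon^5,\qquad \|\dot w\|_r\le C(\|\mathcal Aw\|_r+\varepsilon^5)\quad(r=s-1,\,s-2). \tag{A.6}$$
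In particular $\|\dot\Phi\|_{s-1}\le C\varepsilon^3$.

Consider the energy
$$\mathcal N^2=\sum_{|\alpha|\le s}\langle\mathcal M\,\partial^\alpha w,\partial^\alpha w\rangle,$$
which is equivalent to $\|w\|_s^2$. Differentiating (A.4) gives
$$\mathcal M\,\partial^\alpha\dot w=\mathcal A\,\partial^\alpha w-\partial^\alpha\mathcal F-[\partial^\alpha,\mathcal M]\dot w .$$
The operator $\mathcal A$ is skew-symmetric. By (A.1), $\|\dot{\mathcal M}\|\le C\varepsilon^3$ on $\mathcal X_0$. Since $[\partial^\alpha,B^{-1}]=-B^{-1}[\partial^\alpha,B]B^{-1}$, estimates (A.2) and (A.6) bound the commutator term by $C\varepsilon^2(\|w\|_s+\varepsilon^5)$. Therefore
$$\partial_t\,\mathcal N^2\le C\big(\varepsilon^2\mathcal N^2+\varepsilon^5\mathcal N\big).$$
For $t\le T/\varepsilon$ this yields $\|w\|_s\le C\varepsilon^4$.

The difference $\varphi=f-\Theta f^{\rm N}$ satisfies
$$\partial_\tau\varphi=-\Theta\{\varphi,\chi\mathcal H\}-\Theta\{\Theta f^{\rm N},\chi\mathcal H-\chi\mathcal H_0(f^{\rm N})\}-\Theta\{\Theta f^{\rm N}-f^{\rm N},\chi\mathcal H_0(f^{\rm N})\}.$$
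Since $f^{\rm N}$ is smooth, the last two terms are $O(\|\varphi\|_{H^s}+\varepsilon^2+\Lambda^{-1})$ in $H^s$. By (5.1) and (2.1) we get $\|\varphi\|_{H^s}\le C(\varepsilon^2+\Lambda^{-1})$.

For small $\varepsilon$ and large $\Lambda$, both bounds in (A.5) are thus strictly improved. The solution of (A.3) therefore exists up to $\tau=T$ and obeys these estimates.

### A.3 Removing the cutoffs

For fixed $\varepsilon$, the approximations $(f,w,\Phi)$ are bounded in $H^s\times\mathcal X_s\times\mathcal X_s$. They are uniformly Lipschitz in time in the spaces with index $s-1$. As $\Lambda\to\infty$, a subsequence converges weakly at each time, and locally uniformly together with its first spatial derivatives.

The functions $F_1$ and $F_0$ of (3.2) are bounded in $L^2$ and $L^{6/5}$ and converge locally uniformly. So they converge weakly, and (3.1) holds in the limit. The equations (A.3), integrated in time, pass to the limit as well. The limit satisfies (A.4) with $\Theta=1$, and the bounds (3.7). Differentiating the equations repeatedly shows that it is a classical solution.

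The Hamiltonian $\chi\mathcal H$ differs from $\chi\mathcal H_0(f^{\rm N})$ by $O(\varepsilon^2)$ in $C^2$. Hence $f$ is transported within the set where $\chi=1$, and the cutoff $\chi$ can be dropped.

For (1.5) and (3.6), the Hamiltonian is again $\mathcal H_0(f)+O(\varepsilon^2)$ in $H^{s+1}(\mathcal B)$. The same argument applies with $w$ omitted.

### A.4 Recovering Einstein's equations

Equation (3.1), with $w=Pw$, has the following content.

- Both constraints hold.
- The tensor $\delta\mathcal K/\delta g$ has zero Euclidean trace.
- The tensor $\delta\mathcal K/\delta\Pi$ is orthogonal to all tensors $LV$.
- The TT parts of $16\pi\,\delta\mathcal K/\delta\Pi$ and $-16\pi\,\delta\mathcal K/\delta g$ are $2w_\kappa$ and $\frac12\Delta w_h$. By (3.5) these equal $\dot h$ and $\dot\kappa$.

Hence the defects in the evolution equations have the form
$$\dot g-16\pi\frac{\delta\mathcal K}{\delta\Pi}=\phi'\delta,\qquad \dot\Pi+16\pi\frac{\delta\mathcal K}{\delta g}=LV'.$$
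Together they define a field $\Psi\in\mathcal X_0$ with components $\phi',V'$.

We use the standard consequence of the contracted Bianchi identity. Where the constraints hold, their time derivative vanishes for every lapse and shift, if it is computed from (1.1) and the evolution equations in (1.3). Our solution satisfies the constraints at all times. Therefore the linearized constraints annihilate $\Psi$.

This means that $\langle B\Psi,\Psi'\rangle=0$ for every $\Psi'$ with only lapse and shift components. Choose these components to be $-\phi'$ and $V'$. By (2.4) and (A.1),
$$0=\langle B\Psi,\Psi'\rangle\ge(1-C\varepsilon^2)\|\Psi\|_0^2 .$$
Thus $\Psi=0$, and (1.3) holds. $\square$

## Appendix B: Proof of Lemma 6.1

For $\eta=0$ we have $G(u)={\rm const}\cdot u_+^{5/2}$. The Lane–Emden solution of index $5/2$ has compact support and is strictly decreasing, and by scaling it can have any mass [3]. Call it $\psi$, with density $\rho$. For this solution (6.1) is a classical stability property of polytropes. We include the proof.

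The operator $\sqrt{G'}\,\mathcal U\sqrt{G'}$ is compact on $L^2$ of a ball containing the star. It therefore suffices to show that
$$\int\sigma\,\mathcal U[\sigma]<\int\sigma^2/G'\qquad\text{whenever }\sigma\ne0,\quad \int\sigma=0,\quad\int y\sigma=0 .$$
On spherical harmonics of degree $\ell$, the operator $\mathcal U$ has the positive radial kernel $\frac{4\pi}{2\ell+1}r_<^\ell r_>^{-\ell-1}$.

For $\ell=1$ we have $\partial_i\rho=G'\,\mathcal U[\partial_i\rho]$, and the radial factor of $\partial_i\rho$ has one sign. By the Perron–Frobenius theorem the largest eigenvalue is $1$, attained only on the span of the $\partial_i\rho$. These functions are excluded by $\int y\sigma=0$.

For $\ell\ge2$ the kernel is at most $\frac35$ times that for $\ell=1$. So the eigenvalues are at most $\frac35$.

For $\ell=0$ put $\mathsf m(r)=\int_{|y|<r}\sigma$. It vanishes at the centre and at the surface, and
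$$\int\sigma\,\mathcal U[\sigma]=\int\frac{\mathsf m^2}{r^2}\,dr,\qquad \int\frac{\sigma^2}{G'}=\int\frac{(\mathsf m')^2}{4\pi r^2G'}\,dr .$$
Let $\sigma$ maximize the quotient of these two expressions, with value $\lambda_*$. Passing to $|\mathsf m|$, we may assume $\mathsf m\ge0$.

We test the Euler–Lagrange equation with $\sigma_0=3\rho+r\rho'$, for which $\mathsf m_0=4\pi r^3\rho$. We have $\sigma_0/G'=\frac65\psi+r\psi'$. The Poisson equation then gives $-(\sigma_0/G')'=\mathsf m_0r^{-2}-\frac15\psi'$. Hence
$$\int\frac{\mathsf m\,\mathsf m_0}{r^2}\,dr=\lambda_*\int\frac{\sigma\sigma_0}{G'}=\lambda_*\int\mathsf m\Big(\frac{\mathsf m_0}{r^2}-\frac{\psi'}5\Big)dr .$$
Since $\psi'<0$, it follows that $\lambda_*<1$. This proves (6.1) for $\eta=0$.

After writing $\sigma=\sqrt{G'}\,\varsigma$, inequality (6.1) compares operators which depend continuously in norm on $\sqrt{G'(\psi)}\in L^\infty$. It therefore persists under small perturbations, with a smaller $c_0$.

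As $\eta\to0$, the function $G$ converges in $C^1_{\rm loc}$. Consider the map
$$(\psi,\lambda)\mapsto\Big(\psi-\mathcal U[G(\psi)]+\lambda,\ \int G(\psi)\Big)$$
on continuous radial functions on a ball larger than the star. At $\eta=0$ its derivative is Fredholm of index zero. It is injective by (6.1), as in the proof of Lemma 6.2. The implicit function theorem gives $\psi_a$ for small $\eta>0$, and elliptic regularity shows that it is smooth. $\square$

## References

[1] R. Arnowitt, S. Deser, C. W. Misner, The dynamics of general relativity, in *Gravitation* (L. Witten, ed.), Wiley, 1962.

[2] S. Bauer, Post-Newtonian dynamics at order 1.5 in the Vlasov–Maxwell system, arXiv:math-ph/0602031.

[3] J. Binney, S. Tremaine, *Galactic Dynamics*, 2nd ed., Princeton University Press, 2008.

[4] L. Blanchet, T. Damour, G. Schäfer, Post-Newtonian hydrodynamics and post-Newtonian gravitational wave generation for numerical relativity, Mon. Not. R. Astron. Soc. 242 (1990), 289.

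[5] W. L. Burke, Gravitational radiation damping of slowly moving systems calculated using matched asymptotic expansions, J. Math. Phys. 12 (1971), 401.

[6] J. Campos, M. del Pino, J. Dolbeault, Relative equilibria in continuous stellar dynamics, Commun. Math. Phys. 300 (2010), 765.

[7] S. Chandrasekhar, F. P. Esposito, The 2½-post-Newtonian equations of hydrodynamics and radiation reaction in general relativity, Astrophys. J. 160 (1970), 153.

[8] Y. Choquet-Bruhat, Problème de Cauchy pour le système intégro-différentiel d'Einstein–Liouville, Ann. Inst. Fourier 21 (1971), 181.

[9] J. Ehlers, A. Rosenblum, J. N. Goldberg, P. Havas, Comments on gravitational radiation damping and energy loss in binary systems, Astrophys. J. 208 (1976), L77.

[10] G. M. Kremer, Boltzmann equation in the 2½-post-Newtonian approximation, arXiv:2604.27575.

[11] M. Kunze, A. D. Rendall, Simplified models of electromagnetic and gravitational radiation damping, arXiv:gr-qc/0105045.

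[12] M. Kunze, H. Spohn, Post-Coulombian dynamics at order 1.5, arXiv preprint, February 2001.

[13] T. A. Oliynyk, Post-Newtonian expansions for perfect fluids, Commun. Math. Phys. 288 (2009), 847.

[14] T. A. Oliynyk, Cosmological post-Newtonian expansions to arbitrary order, Commun. Math. Phys. 295 (2010), 431.

[15] P. C. Peters, Gravitational radiation and the motion of two point masses, Phys. Rev. 136 (1964), B1224.

[16] K. Pfaffelmoser, Global classical solutions of the Vlasov–Poisson system in three dimensions for general initial data, J. Differential Equations 95 (1992), 281.

[17] T. Regge, C. Teitelboim, Role of surface integrals in the Hamiltonian formulation of general relativity, Ann. Phys. 88 (1974), 286.

[18] A. D. Rendall, The Newtonian limit for asymptotically flat solutions of the Vlasov–Einstein system, Commun. Math. Phys. 163 (1994), 89.

[19] G. Schäfer, The gravitational quadrupole radiation-reaction force and the canonical formalism of ADM, Ann. Phys. 161 (1985), 81.

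[20] G. Schäfer, A. Gopakumar, A minimal no-radiation approximation to Einstein's field equations, arXiv:gr-qc/0310041.

[21] Proof of the Einstein quadrupole formula for solutions of the Einstein–Vlasov system close to Minkowski spacetime, arXiv:2309.00431.
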